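\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vn}{\mathbf n}
\newcommand{\ve}{\mathbf e}
\newcommand{\vH}{\mathbf H}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\tg}{\widetilde\nabla}
\newcommand{\td}{\widetilde{\rm div}\,}
\newcommand{\cO}{\mathcal O}
\newcommand{\cOs}{\mathcal O_*}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
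\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\pz}{\partial_z}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title{Collision and rebound of a rigid ball in a heat conducting gas governed by the full Navier-Stokes-Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a rigid ball moving freely in a spherical container filled with a viscous, heat conducting perfect gas. The transport coefficients are proportional to the square root of the temperature, and both walls are no-slip and thermally insulated. Initially the ball is at the centre, and the density and the temperature are constant. For a thin gap and a slow ball we identify a threshold $W_\gamma$ for the kinetic energy per unit area. It is finite exactly when the adiabatic exponent satisfies $\gamma<2$. Below the threshold the ball rebounds without touching the wall. Above it, and for $\gamma<7/4$, the strong solution exists until the ball hits the wall, in finite time and with non-zero speed. This range contains air and the monatomic gases. For a ball driven at constant speed we reach contact with finite work for all $\gamma<2$.
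\end{abstract}

\medskip
{\bf Keywords:} compressible Navier-Stokes-Fourier equations, time-varying domain, fluid-structure interaction, no-collision paradox

\section{Introduction}\label{i}

The density $\vr$, velocity $\vu$ and temperature $\vt$ of a viscous heat conducting gas free of external forces satisfy
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{i1}\\
\vr(\partial_t\vu+\vu\cdot\Grad\vu)+\Grad p&=\Div\bS,\label{i2}\\
c_v\vr(\partial_t\vt+\vu\cdot\Grad\vt)+p\,\Div\vu+\Div\mathbf q&=\bS:\Grad\vu.\label{i3}
\end{align}
We take the gas to be perfect, with pressure $p=\vr\vt$, constant specific heat $c_v>0$ and adiabatic exponent $\gamma=1+1/c_v$. The stress and the heat flux are
\begin{equation}\label{i4}
\bS=\sqrt\vt\;\bS_0(\Grad\vu),\qquad
\bS_0(G)=\mu\Big(G+G^t-\frac23\,{\rm tr}\,G\;\mathbb I\Big)+\eta\,{\rm tr}\,G\;\mathbb I,\qquad
\mathbf q=-\kappa\sqrt\vt\,\Grad\vt,
\end{equation}
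with constants $\mu,\kappa>0$ and $\eta\ge0$. For $\gamma=5/3$ and $\eta=0$ these are the laws that kinetic theory gives for a gas of hard spheres \cite{CC}.

The gas occupies the time dependent domain $\Omega_t=\Omega\setminus\overline{B_t}$, where
\[
\Omega=\{|x|<R+1\},\qquad B_t=\{|x-(h(t)-1)\ve_3|<R\}.
\]
For $h\le1$, the number $h$ is the distance between the ball and the wall. We impose
\begin{equation}\label{i5}
\vu=0\ \text{ on }\partial\Omega,\qquad \vu=h'\ve_3\ \text{ on }\partial B_t,\qquad \mathbf q\text{ is tangent to }\partial\Omega_t .
\end{equation}
The ball has mass $M$ and obeys Newton's law
\begin{equation}\label{i6}
Mh''=\int_{\partial B_t}\ve_3\cdot(\bS-p\mathbb I)\,\omega\dd S,
\end{equation}
where $\omega$ is its outer unit normal. It starts from the centre with speed $V>0$:
\begin{equation}\label{i7}
h(0)=1,\quad h'(0)=-V,\quad \vr(0,\cdot)=\vt(0,\cdot)=1,\quad \vu(0,x)=-V\chi(|x|-R)\,\ve_3 .
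\end{equation}
Here $\chi$ is any fixed smooth function with $\chi(0)=1$ and $\chi(1)=0$. The data are invariant under all orthogonal maps fixing $\ve_3$. By uniqueness so is the solution, and therefore the horizontal force and the torque vanish. Thus \eqref{i6} describes a free ball.

Our aim is to decide whether the ball reaches the wall.

Weak solutions of the Navier-Stokes-Fourier system in domains with prescribed motion were constructed by Kreml, M\'acha, Ne\v casov\'a and Wr\'oblewska-Kami\'nska \cite{KMNW,KMNW2}, following the barotropic case \cite{FKNNS}. In these works the domain is transported by a regular flow, so different parts of its boundary never meet. For rigid bodies in a compressible fluid, weak solutions were obtained in \cite{DE,Fe} and strong solutions in \cite{BG,HMTT}. These theories either stop before contact or do not say whether it occurs.

In an \emph{incompressible} fluid with no-slip conditions, the drag on a ball near a wall is of order $|h'|/h$, see \cite{Br}, and a ball cannot reach a flat wall in finite time \cite{He,Hi,HT}. This is the no-collision paradox. Roughness \cite{GH} and slip \cite{GHW} are known to remove it.

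For \emph{compressible} fluids, Jin, Ne\v casov\'a, Oschmann and Roy \cite{JNOR} proved collision for a heavy body with a $C^{1,\alpha}$ tip, provided $p=\vr^\gamma$, $\gamma>3$ and $\alpha<\min\{\frac13,\frac{3(\gamma-3)}{4\gamma+3}\}$. Ne\v casov\'a and Oschmann \cite{NO} extended this to heat conducting fluids. Both results rely on the roughness of the tip, and the survey \cite{Os} describes the case of a ball as out of reach. On the other hand, formal and numerical studies of lubrication models indicate that compressibility can lead to contact \cite{KS,GCK,BCC}, and the trapping of gas in a rapidly squeezed film is classical \cite{La}. We establish this mechanism for the full system \eqref{i1}--\eqref{i7}, and we determine the energy it requires. We know of no earlier collision theorem for a smooth body in a heat conducting gas with no-slip walls.

The proof has the following steps.
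\begin{enumerate}
\item We compare the solution with a flow in which every column of gas across the gap is compressed adiabatically. If $d$ is the local width of the gap, then $\vr=1/d$ and $\vt=d^{1-\gamma}$. The energy stored at contact is finite exactly when $\gamma<2$.
\item We measure lengths in units of $d$ and velocities in units of the local speed of sound. Because of the factor $\sqrt\vt$ in \eqref{i4}, the rescaled system has constant coefficients at leading order. The remaining terms contain two small parameters, the slope of the gap and the Mach number. Both tend to zero at the contact point, but infinitely many acoustic time units pass there before the impact.
\item Derivatives across the gap are damped, and we estimate them by a one-dimensional argument. The splitting into normal and tangential derivatives goes back to Matsumura and Nishida \cite{MN}.
\item The column averages of $\vr$ and $\vt$ are not damped. We control their second tangential derivatives with a weight that decreases as the gap closes, and recover the first derivatives from Hardy's inequality.
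\item The resulting bounds hold up to contact. They reduce \eqref{i6} to a small perturbation of a conservative ordinary differential equation.
\end{enumerate}

Section \ref{m} contains the hypotheses and the main result. In Section \ref{p} we transform the problem and introduce the norms. The uniform bounds are derived in Section \ref{u}, and the proof is completed in Section \ref{s}. Section \ref{d} comments on the scope of the result.

\section{Preliminaries}\label{m}

\subsection{Hypotheses}

The constants $\gamma>1$, $\mu$, $\eta$, $\kappa$ and the profile $\chi$ are arbitrary and fixed.

{\it Hypothesis on the speed.} For some fixed $b\in(0,1/2)$,
\begin{equation}\label{h1}
R^{b-1}\le V\le R^{-b}.
\end{equation}
For large $R$ the ball is therefore much slower than sound, while sound travels much less than the distance $R$ in the time $1/V$.

{\it Hypothesis on the mass.} The kinetic energy of the ball per unit area is a fixed number $K>0$:
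\begin{equation}\label{h2}
\tfrac12MV^2=4\pi R^2K .
\end{equation}
We compare $K$ with the work of adiabatic compression,
\[
W(h)=c_v\Big(\frac12\int_{-1}^1\big(1+(1-h)s\big)^{1-\gamma}\dd s-1\Big),\qquad 0<h<2 .
\]
This function is strictly convex, $W(1)=W'(1)=0$, and
\begin{equation}\label{h3}
W_\gamma:=W(0+)=\begin{cases}\dfrac1{\gamma-1}\Big(\dfrac{2^{1-\gamma}}{2-\gamma}-1\Big)&\text{if }\gamma<2,\\[2mm] \infty&\text{if }\gamma\ge2 .\end{cases}
\end{equation}

\subsection{Strong solutions, main result}

We transfer functions on $\Omega_t$ to a fixed domain by a diffeomorphism depending smoothly on $h$.

\begin{Definition}\label{D1}
A \emph{strong solution} on $[0,T)$ consists of $h\in C^2([0,T))$ with $0<h<2$, positive functions $\vr,\vt$ and a field $\vu$ which satisfy \eqref{i1}--\eqref{i7} and, on compact subintervals,
\[
\vr\in C_tH^2,\quad \partial_t\vr\in C_tH^1,\quad \vu,\vt\in C_tH^2\cap L^2_tH^3,\quad \partial_t\vu,\partial_t\vt\in C_tL^2\cap L^2_tH^1 .
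\]
For a \emph{driven ball} we replace \eqref{i6} by $h(t)=1-Vt$.
\end{Definition}

Let $d(t,x)={\rm dist}(x,\partial B_t)+{\rm dist}(x,\partial\Omega)$. Below, $o(1)$ stands for a quantity bounded by $CR^{-c_0}$, where $C,c_0>0$ depend only on the fixed parameters.

\begin{Theorem}\label{T1}
Assume \eqref{h1} and, for a free ball, \eqref{h2}. If $R$ is large enough, the following holds.
\begin{enumerate}
\item[(i)] {\bf Collision.} Let $\gamma<7/4$ and $K>W_\gamma$. Then there is a unique strong solution on a bounded interval $[0,T)$ with
\[
h(T-)=0,\qquad h'(T-)=-V\Big(\sqrt{1-W_\gamma/K}+o(1)\Big).
\]
\item[(ii)] {\bf Rebound.} Let $K<W_\gamma$, which is no restriction if $\gamma\ge2$. Define $h_K\in(0,1)$ by $W(h_K)=K$. Then a unique strong solution exists up to a time $T>0$ at which the ball is back at the centre, and
\[
\min_{[0,T]}h=h_K+o(1),\qquad h'(T)=V(1+o(1)).
\]
\item[(iii)] {\bf Driven ball.} Fix $h_1\in(0,1)$; if $\gamma<2$, we also allow $h_1=0$. Then a unique strong solution exists on $[0,T)$, $T=(1-h_1)/V$. The total work done on the gas is $4\pi R^2(W(h_1)+o(1))$.
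\end{enumerate}
In all three cases, uniformly for $t<T$ and $x\in\Omega_t$,
\begin{equation}\label{m1}
\vr=(1+o(1))\,d^{-1},\qquad \vt=(1+o(1))\,d^{1-\gamma}.
\end{equation}
\end{Theorem}

In particular, the collision involves no vacuum. The density and the temperature stay bounded below, and they blow up only at the point of contact.

\section{The transformed problem}\label{p}

From now on $0<h<3/2$. Constants implied by $\lesssim$ and $\approx$ depend only on the fixed parameters, and not on $R$, $V$, $h$ or $t$.

\subsection{Reference domain}

For $\omega\in S^2$, let $R+\psi(\omega)$ be the distance from the point $-\ve_3$ to $\partial\Omega$ in the direction $\omega$. Solving a quadratic equation gives
\[
\psi=(1+\omega_3)\big(1+R^{-1}\psi_R(\omega_3)\big),
\]
with $\psi_R$ bounded in $C^\infty([-1,1])$ uniformly in $R$. On $\mathcal M=S^2\times(0,1)$ we define
\begin{gather*}
\Phi_h(\omega,z)=-\ve_3+(R+z\psi)\,\omega+(1-z)h\,\ve_3,\\
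j=\psi-h\omega_3,\qquad g=h+1+\omega_3,\qquad \ep=\sqrt g/R .
\end{gather*}
The function $j$ is the width of the gap up to a factor close to one, $g\approx j$ is a more convenient weight, and $\ep$ measures the slope of the gap. We often use
\begin{equation}\label{p0}
\int_{S^2}g^{-s}\dd\omega\lesssim h^{1-s}\quad(s>1),\qquad \int_{S^2}g^{-s}\dd\omega\lesssim1\quad(s<1).
\end{equation}

We introduce the operators
\[
Y_i=(\ve_i\times\omega)\cdot\nabla_\omega,\qquad Z_i=\sqrt g\,Y_i,\qquad \tg=j\Grad,\qquad \td=j\,\Div .
\]
The list of all products of exactly $k$, or at most $k$, fields $Z_i$ applied to $F$ is denoted by $Z^kF$, or $Z^{\le k}F$.

A \emph{symbol} is a function of $(h,\omega,z)$ whose derivatives of all orders with respect to $g\partial_h$, $Z_i$ and $\pz$ are bounded uniformly in $h$ and $R$. We write $\cO$ for a symbol, possibly multiplied by a power of $h'/V$. We write $\cO(F_1,\dots,F_k)$ for a linear combination of the components of $F_1,\dots,F_k$ with such coefficients. Since $|Y_ig|\lesssim\sqrt g$, the functions $\sqrt g$, $Z_ig/g$, $h/g$, $j/g$, $g/j$ and $g^{-1/2}\nabla_\omega\psi$ are symbols.

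\begin{Lemma}\label{L1}
For large $R$, the map $\Phi_h$ is a diffeomorphism of $\overline{\mathcal M}$ onto the closure of the fluid domain. Its Jacobian is $J=R^2j(1+\ep\cO)$, and $|d\circ\Phi_h-j|\lesssim j/R$. Moreover
\begin{equation}\label{p1}
\tg=\vn\,\pz+\ep\sum_i\mathbf a_iZ_i,\qquad \vn=\omega+\ep\cO,\qquad \mathbf a_i=\cO,
\end{equation}
and conversely $\pz F=\cO(\tg F)$ and $\ep Z_iF=\cO(\tg F)$.
\end{Lemma}

\begin{proof}
Put $r=R+z\psi$. We have $\pz\Phi_h=\psi\omega-h\ve_3=j\cO$. For $\mathbf t\perp\omega$ we have ${\rm d}\Phi_h(\mathbf t)=r\mathbf t+z(\nabla_\omega\psi\cdot\mathbf t)\omega$. The vector $\mathbf N=\omega-z\nabla_\omega\psi/r$ is orthogonal to all ${\rm d}\Phi_h(\mathbf t)$, and
\[
j_1:=\mathbf N\cdot\pz\Phi_h=j+zh\,\nabla_\omega\psi\cdot\ve_3/r=j(1+\ep\cO).
\]
Hence $J=r^2j_1>0$. The two boundary spheres are mapped diffeomorphically onto $\partial B_t$ and $\partial\Omega$, so $\Phi_h$ is a diffeomorphism by a degree argument. Taking scalar products with $\pz\Phi_h$ and ${\rm d}\Phi_h(\mathbf t)$, one checks that
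\[
\Grad F=r^{-1}\nabla_\omega F+\big(\pz F+hr^{-1}\ve_3\cdot\nabla_\omega F\big)\,\mathbf N/j_1 .
\]
This gives \eqref{p1} with $\vn=j\mathbf N/j_1=j\Grad z$. The converse relations follow from the chain rule. Finally, along the segment $z\mapsto\Phi_h(\omega,z)$ the gradients of the two distance functions differ from $\pm\omega$ by at most $C/R$, and $\omega\cdot\pz\Phi_h=j$. This gives the bound for $d$.
\end{proof}

It follows that $[Z_i,\tg]F$ and $[\pz,\tg]F$ are of the form $\cO(\tg F)$. Also, when $\tg$ is integrated by parts against $\dd\omega\dd z$ times powers of $g$ and $j$, the additional zero order coefficient is $\ep\cO$.

\subsection{Rescaled equations}

Let $\vw=\partial_t\Phi_h=(1-z)h'\ve_3$. We define
\[
c=j^{(1-\gamma)/2},\qquad \nu=c/j,\qquad \fm=V/c .
\]
These are the local scales of the speed of sound, of the acoustic frequency and of the Mach number. They do not depend on $z$, and $\nu\fm=V/j$. The new unknowns $\sigma,\tau,\vv$ are given by
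\begin{equation}\label{p2}
\vr=j^{-1}e^\sigma,\qquad \vt=c^2e^\tau,\qquad \vu=\vw+c\,\vv .
\end{equation}
With $\partial_t$ taken at fixed $(\omega,z)$, put
\[
\cT=\nu^{-1}\partial_t,\qquad \cD=\cT+\vv\cdot\tg,
\]
so that $\nu\cD$ is the material derivative. We write $\cOs$ in place of $\cO$ when the coefficients may also be multiplied by smooth functions of $(\sigma,\tau)$. Set
\begin{gather*}
Q=\tg\log\vt=\tg\tau+\ep\cO,\qquad
G=c^{-1}\tg\vu=\tg\vv+\ep\cO(\vv)-(h'/c)\,\ve_3\otimes\vn,\\
\bT=e^{\tau/2}\,\bS_0(\tg\vv),\qquad \vH=e^{3\tau/2}Q,\qquad f=j^\gamma h'' .
\end{gather*}

We multiply \eqref{i1}, \eqref{i2}, \eqref{i3} by $(\nu\vr)^{-1}$, $(\nu\vr c)^{-1}$, $(\nu\vr\vt)^{-1}$, respectively. By Lemma \ref{L1},
\[
\nu^{-1}\Div\vw=\cT\log J=\cT\log j+\ep\fm\cO .
\]
Also $c_v\log c^2=-\log j$. Hence the leading compression terms cancel in the first and in the third equation. Using further $\tg\log j=\ep\cO$, $\tg\vn=\ep\cO$ and $\cT\log j=\fm\cO$, we obtain
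\begin{align}
\cD\sigma+\td\vv&=\ep\cO(\vv,\fm),\label{C}\\
\cD\vv+e^\tau\tg(\sigma+\tau)-e^{-\sigma}\td\bT&=\cF-(1-z)f\ve_3,\label{M}\\
c_v\cD\tau+\td\vv-\kappa e^{-\sigma-\tau}\td\vH&=\cG,\label{T}
\end{align}
where
\begin{align*}
\cF&=\fm\,\cOs(\vv,\tg\tau)+\ep\,\cOs(1,\vv,\tg\vv,\tg\tau,\vv\otimes\vv,\vv\otimes\tg\tau),\\
\cG&=e^{-\sigma-\tau/2}\,\bS_0(G):G+\ep\,\cOs(\vv,\fm,Q).
\end{align*}
We shall use the normal derivatives
\begin{equation}\label{p3}
\zeta=\pz\sigma,\qquad \varphi=|\vn|^{-2}\,\vn\cdot Q=\pz\tau+\ep\cO(1,Z\tau).
\end{equation}
The coefficients in \eqref{p3} do not involve $h'$. The boundary conditions \eqref{i5} become
\[
\vv=0,\qquad \varphi=0\qquad\text{for }z=0,1 .
\]

\subsection{Local solvability}

The next lemma is the classical local theory, see \cite{VZ} for a fixed domain and \cite{BG,HMTT} for a rigid body. We recall the argument because we need a particular continuation criterion. Here $R$ is fixed and the norms are unweighted.

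\begin{Lemma}\label{L2}
There is a unique local strong solution. It extends beyond a finite time $T$ if, on $[0,T)$, the function $h$ stays in a compact subset of $(0,3/2)$ and
\[
\sup_t\Big(\|\log\vr\|_{H^2}+\|(\vu,\log\vt)\|_{L^\infty}+\|Y^{\le1}\Grad(\vu,\vt)\|_{L^2}\Big)+\int_0^T\|\Grad(\vu,\vt)\|_{L^\infty}^2\dd t<\infty .
\]
\end{Lemma}

\begin{proof}
Consider the space of fields $\boldsymbol\phi\in H^1(\mathcal M)$ that vanish at $z=1$ and are equal to a constant vector $\ell(\boldsymbol\phi)\ve_3$ at $z=0$. Equations \eqref{i2} and \eqref{i6} together say that, for all such $\boldsymbol\phi$,
\begin{equation}\label{p4}
\int_{\mathcal M}J\vr\,\partial_t\vu\cdot\boldsymbol\phi+M\ell(\partial_t\vu)\ell(\boldsymbol\phi)+\int_{\mathcal M}J\,\bS:\Grad\boldsymbol\phi
=\int_{\mathcal M}J\Big(p\,\Div\boldsymbol\phi-\vr\big((\vu-\vw)\cdot\Grad\vu\big)\cdot\boldsymbol\phi\Big).
\end{equation}
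So the ball only adds a non-negative term to the mass form of a coercive parabolic problem. Equation \eqref{i3} has the analogous form in $H^1(\mathcal M)$. For a driven ball one takes $\ell(\boldsymbol\phi)=0$.

Given $(\bar\vu,\bar\vt)$ in the class of Definition \ref{D1}, define $\bar h$ by $\bar h'=\ell(\bar\vu)$. Solve the linear continuity equation, whose velocity $\bar\vu-\bar\vw\in L^2_tH^3$ vanishes on $\partial\mathcal M$. Then solve the two parabolic problems with frozen coefficients and right-hand sides. Differentiating them in time and testing with $\partial_t\vu$, $\partial_t\vt$ bounds the time derivatives, and elliptic regularity gives the $H^2$ and $H^3$ bounds. After H\"older's inequality with exponents $2,3,6$ and interpolation, the contributions of the frozen functions other than their initial values carry a positive power of the length of the time interval. Hence, for a short time, the iteration preserves a ball. It is a contraction in $L^\infty_tL^2\cap L^2_tH^1$, and the same difference estimate gives uniqueness. The existence time depends only on the $H^2$ norms of the data, on the lower bounds of $\vr,\vt$, and on the distance of $h$ from $\{0,3/2\}$.

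Under the stated bounds, $\partial_t\vr$ is bounded in $L^2$. Let
\[
y=\int_{\mathcal M}J\vr\big(|\partial_t\vu|^2+c_v|\partial_t\vt|^2\big)+M|h''|^2 .
\]
In the time-differentiated equations the highest terms are bounded by
\[
\|\partial_t\vr\|_{L^2}\|\partial_t(\vu,\vt)\|_{L^4}^2
\quad\text{and}\quad
\|\Grad(\vu,\vt)\|_{L^\infty}\|\partial_t(\vu,\vt)\|_{L^2}\|\partial_t(\vu,\vt)\|_{H^1}.
\]
Thus $y'\le C(1+\|\Grad(\vu,\vt)\|^2_{L^\infty})(1+y)$, and $y$ is bounded. Moreover $\Grad(\vu,\vt)$ is bounded in $L^2_zL^8_\omega$, and $H^{3/4}(\mathcal M)\subset L^\infty_zL^{8/3}_\omega$. So the terms quadratic in the gradients are bounded in $L^2$ by $C\|(\vu,\vt)\|_{H^2}^{3/4}$. Elliptic regularity now bounds $(\vu,\vt)$ in $H^2$, and the solution can be continued.
\end{proof}

\subsection{Weighted norms}\label{p:norms}

We work on a time interval $[0,T_1)$ on which one of the following two situations occurs.
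\begin{itemize}
\item {\bf Case I:} $\gamma<2$ and $-2V\le h'\le-v_*V/2$, with a fixed $v_*>0$. We put
\[
\beta=\tfrac18\min\{b,\gamma-1,2-\gamma\},\qquad a=\tfrac14(\gamma-1)+\beta .
\]
\item {\bf Case II:} $\gamma>1$, $h_*\le h\le4/3$, $|h'|\le2V$ and $T_1\le s_*/V$, with fixed $h_*,s_*>0$. We put $a=\beta=b/8$.
\end{itemize}
In both cases $0<a<1/2$, $\beta<1/16$ and $T_1\lesssim1/V$. Define
\[
A=\sqrt V\,g^aR^{-2\beta},\qquad \Lambda=\sqrt\fm\,\ep^\beta,\qquad \lambda(t)=Vh^{\beta-1}R^{-2\beta}.
\]
In Case I we have $\fm\approx Vg^{(\gamma-1)/2}$ and $\ep/\fm\approx g^{(2-\gamma)/2}/(RV)$. In Case II we have $g\approx1$. Therefore \eqref{h1} gives, in both cases,
\begin{equation}\label{p5}
\fm+\frac\ep\fm\lesssim\ep^{8\beta},\qquad A^2\approx\fm\,\ep^{4\beta},\qquad \nu\Lambda^2\lesssim\lambda,\qquad \int_0^{T_1}\lambda\dd t\lesssim R^{-2\beta}.
\end{equation}

We use the norms
\[
\|F\|^2=\int_{\mathcal M}|F|^2\,\frac{\dd\omega\dd z}{A^2g},\qquad [F]=\|\sqrt\nu F\|,
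\]
and we denote by $\langle\cdot,\cdot\rangle$ the scalar product belonging to $[\,\cdot\,]$. Further,
\[
\|F\|_0=\|F\|,\quad \|F\|_H=\|F\|+\|\tg F\|,\quad \|F\|_Z=\|F\|+\|ZF\|,\quad \|F\|_*=\|F\|_H+\|ZF\|_H .
\]
From \eqref{p0} and \eqref{p5} we get
\begin{equation}\label{p6}
\|\ep\|+\|\fm\|\lesssim R^{-2\beta},\qquad [\ep]^2\lesssim R^{-10\beta}\lambda,\qquad \|\nu\fm^2\|\lesssim\lambda .
\end{equation}
Since $\nu f=(h''/V)\,\fm$, we also have
\begin{equation}\label{p7}
\ff:=\|\nu f\|\lesssim R^{-2\beta}|h''|/V .
\end{equation}

\begin{Lemma}\label{L3}
We have
\[
\|\Lambda^{-1}F_1F_2\|\lesssim\|F_1\|_H\|F_2\|_Z,\qquad \sup_{\mathcal M}|\Lambda^{-1}F|\lesssim\|F\|_*,\qquad \|ZF\|\lesssim\|gY^2F\| .
\]
\end{Lemma}

\begin{proof}
Cover $S^2$, with bounded overlap, by discs of radius comparable to $\sqrt g$ on which $g$ is essentially constant. Rescale one of them to the unit disc with variable $y$. Then $|ZF|\approx|\nabla_yF|$ and $|\tg F|\approx|\pz F|+\ep|\nabla_yF|$, and the local part of $\|F\|$ is comparable to $A^{-1}\|F\|_{L^2}$.

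Let $1-2/p=\beta$. We apply the trace inequality on boxes of height $1$ and horizontal size $\ep$, and sum using $\ell^2\subset\ell^p$. This gives
\[
\|F\|_{L^\infty_zL^p_y}\lesssim\ep^{-\beta}\big(\|F\|_{L^2}+\|\tg F\|_{L^2}\big).
\]
In two dimensions $H^1\subset L^{2/\beta}$ and $W^{1,p}\subset L^\infty$. Since $A\ep^{-\beta}\approx\Lambda$, the first two inequalities follow.

For the third one, let $s=-2a\in(-1,0)$ and $x=1+\omega_3$. As $1-\omega_3^2\le2g$,
\[
{\rm div}_\omega(g^s\nabla_\omega\omega_3)=sg^{s-1}(1-\omega_3^2)-2\omega_3g^s\ge2(1+s)g^s-2xg^s,
\]
and $xg^s\lesssim1$. Multiplying by $\phi^2$ and integrating by parts, we find
\[
\int_{S^2}g^s\phi^2\lesssim\int_{S^2}g^{s+1}|\nabla_\omega\phi|^2+\int_{S^2}\phi^2 .
\]
If $\phi$ has zero mean, then $\|\phi\|_{L^2}^2\lesssim\|\nabla_\omega\phi\|_{L^1}^2\lesssim\int g^{s+1}|\nabla_\omega\phi|^2$ by \eqref{p0}. It remains to take $\phi=Y_iF(\cdot,z)$.
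\end{proof}

The weights $\nu$ and $\Lambda$ have bounded logarithmic derivatives, so they can be moved to any factor in Lemma \ref{L3}.

Let $X=(\vv,\sigma,\tau)$ and $X'=(\vv,\tau)$. The energy and the dissipation are
\begin{align*}
E&=R^{-2\beta}+\|Z^{\le1}(\pz\vv,\zeta,\varphi)\|^2+\|\pz\zeta\|^2+\|gY^2X\|^2,\\
D&=\lambda+[Z^{\le1}(\pz^2\vv,\zeta,\pz\varphi)]^2+[\pz\zeta]^2+[\tg(gY^2X')]^2 .
\end{align*}
Until the end of Section \ref{u} we assume that on $[0,T_1)$
\begin{equation}\label{boot}
E\le\delta,\qquad \sup_{\mathcal M}(|\sigma|+|\tau|)\le\delta,\qquad \int_0^{T_1}D\dd t\le1 .
\end{equation}
The constant $\delta\in(0,1)$ will be fixed later, and implied constants do not depend on it. Put
\[
S_1=|Z\sigma|+|Z\tau|,\qquad S_2=S_1+S_1^2+|Z^2\sigma|+|Z^2\tau|,
\]
so that $|Z\cOs|\lesssim1+S_1$ and $|Z^2\cOs|\lesssim1+S_2$.

For $N\in\{0,H,Z,*\}$ we say that $F$ has \emph{type}
\[
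(N,e)\ \text{ if }\|F\|_N^2\lesssim E,\qquad
(N,d)\ \text{ if }\|\sqrt\nu F\|_N^2\lesssim D,\qquad
(N,w)\ \text{ if }\|\sqrt\nu\Lambda F\|_N^2\lesssim D .
\]
By \eqref{p5}, each of the levels $e$ and $d$ implies the level $w$. The table below follows from Lemmas \ref{L1} and \ref{L3}, from \eqref{p3} and \eqref{p6}, and from Poincar\'e's inequality in $z$. The latter applies because $\vv$ and $\varphi$ vanish on the boundary and $\pz\vv$ has zero mean.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l|l}
N&\text{level }e&\text{level }d\\\hline
0&Z^{\le2}\vv,\ Z^{\le1}\tg X,\ \tg^2\sigma,\ S_2&Z^{\le2}\vv,\ Z^{\le2}\tg X',\ Z^{\le1}\tg^2X',\ Z^{\le1}\tg\sigma,\ \tg^2\sigma\\
Z&Z^{\le1}\vv,\ \tg X,\ S_1&Z^{\le1}\vv,\ \tg X,\ Z\tg X',\ \tg^2X'\\
H&Z^{\le1}\vv,\ S_1&Z^{\le2}\vv,\ \tg X,\ Z\tg X'\\
{*}&\vv,\ \ep,\ \fm&Z^{\le1}\vv,\ \tg X',\ \ep
\end{array}
\]
In addition, $Z^2\tau$ has type $(H,w)$. The functions $Q$ and $\varphi$ have the same types as $\tg\tau$, and the same holds for their derivatives.

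We call a function $F$ \emph{small} if $[F]^2\lesssim\delta D$. For instance, $\ep$ is small by \eqref{p6}. We call a number \emph{negligible} if its modulus is $\lesssim\sqrt\delta D+\lambda$. Lemma \ref{L3} gives two rules.

\medskip\noindent
{\bf Rule 1.} Consider a product of at least two factors. Suppose that one has the norm $0$, or two have the norms $H$ and $Z$, and all others have the norm $*$. If one factor has level $w$ and all others have level $e$, the product is small.

\medskip\noindent
{\bf Rule 2.} Consider $\langle F_1\cdots F_{k-1},F_k\rangle$ with $k\ge3$. Suppose that two factors have the norms $0,0$, or three have the norms $0,H,Z$, and all others have the norm $*$. If one factor has level $d$, another has level $w$, and all others have level $e$, the expression is $\lesssim\sqrt E\,D$. Hence it is negligible.

\medskip
Indeed, each use of Lemma \ref{L3} gains a factor $\Lambda\lesssim1$. In Rule 1 we put $\sqrt\nu\Lambda$ on the factor of level $w$. In Rule 2 we do the same, and put the remaining $\sqrt\nu$ on the factor of level $d$.

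\begin{Lemma}\label{L4}
The functions $Z^{\le2}\cF$, $\pz\cF$ and $Z^{\le1}\cG$ are small. The functions $\td\bT$, $\td\vH$, $\cD\sigma$, $\cD\tau$, $\cT\sigma$ and $\cT\tau$ have type $(Z,d)$.
\end{Lemma}

\begin{proof}
Rule 1 shows that the following products are small; the types are indicated on the right.
\begin{equation}\label{p8}
\begin{array}{ll}
\big(|Z^{\le1}\vv|+|\tg X'|\big)\big(|Z^{\le2}\vv|+|Z^{\le1}\tg X|+|\tg^2\sigma|+S_2\big)&\quad(*,d),(0,e),\\[1mm]
S_1\big(|\tg X|+|Z\tg X'|+|\tg^2X'|\big)&\quad(H,e),(Z,d),\\[1mm]
S_1\,|\tg X'|\,\big(|Z^{\le1}\vv|+|\tg X|\big)&\quad(H,e),(*,d),(Z,e).
\end{array}
\end{equation}
The product of $\vv$, $\ep$ or $\fm$ with any function of type $(0,e)$ or $(0,d)$ is small as well. By Leibniz' rule, these products and $\ep$ account for all terms of $Z^{\le2}\cF$, $\pz\cF$ and $Z^{\le1}\cG$. They also account for $Z^{\le1}(\vv\cdot\tg X)$ and for all nonlinear terms of $Z^{\le1}\td\bT$ and $Z^{\le1}\td\vH$. The linear terms of the last two expressions appear in the table. The remaining claims follow from \eqref{C} and \eqref{T}.
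\end{proof}

\section{Uniform bounds}\label{u}

Let $P$ be one of the operators $1$, $Z_i$, $gY_iY_l$, of order $k=0,1,2$. We write $F_P=PF$ and $\widehat P=\nu^{-1}P\nu$. The operator $\widehat P-P$ has lower order, with coefficients that are symbols independent of $z$, and
\begin{equation}\label{u1}
\widehat P\,\cT F=\cT F_P-\frac k2\,\frac{h'}{g\nu}\,F_P,\qquad \frac{h'}{g\nu}=\fm\cO .
\end{equation}
Since $\partial_tg=h'$ and $\vv=0$ on $\partial\mathcal M$, we have the transport identity
\begin{equation}\label{u2}
\langle\cD F,F\rangle=\frac12\frac{\rm d}{{\rm d}t}\|F\|^2+\Big(\frac12+a\Big)\Big\langle\frac{h'}{g\nu}F,F\Big\rangle+\big\langle\cO(\vv,\tg\vv)F,F\big\rangle .
\end{equation}
By Rule 2 the last term is negligible if $F$ has type $(0,e)$. The middle term is negligible if $F$ has type $(0,d)$.

The regularity in Definition \ref{D1} suffices for all computations below. For second derivatives of $\sigma$, identity \eqref{u2} is justified by Friedrichs' commutator lemma, because $\vv\in L^2_tW^{1,\infty}$. We abbreviate
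\[
\mathcal R=\sqrt\delta\,D+\lambda+\ff+\ff^{4/3}.
\]

\subsection{The one-dimensional problem across the gap}\label{u:1}

Let $\mathbb A=\mu\mathbb I+(\mu/3+\eta)\,\omega\otimes\omega$. We differentiate \eqref{C} in $z$, and keep only the linear one-dimensional part of each equation on the left:
\begin{align}
\cD\zeta+\omega\cdot\pz^2\vv&=F_1,\label{u3}\\
\cT\vv+(\zeta+\varphi)\,\omega-\mathbb A\,\pz^2\vv&=F_2-(1-z)f\ve_3,\label{u4}\\
c_v\cT\tau+\omega\cdot\pz\vv-\kappa\,\pz\varphi&=F_3 .\label{u5}
\end{align}
By \eqref{p1} and \eqref{p3},
\begin{align*}
F_1={}&\cO(\vv\otimes\tg\sigma,\tg\vv\otimes\tg\sigma)+\ep\cO(\fm,Z^{\le1}\vv,Z^{\le1}\tg\vv,\tg^2\vv),\\
F_2={}&\cF-\vv\cdot\tg\vv+(1-e^\tau)\tg(\sigma+\tau)+(e^{\tau/2-\sigma}-1)\cO(\tg^2\vv)+\cOs(\tg\tau\otimes\tg\vv)\\
&+\ep\cO(1,Z\sigma,Z\tau,\tg X,Z^{\le1}\vv,Z\tg\vv,\tg^2\vv),\\
F_3={}&\cG-c_v\vv\cdot\tg\tau+(e^{\tau/2-\sigma}-1)\cO(\tg Q)+\cOs(\tg\tau\otimes Q)+\ep\cO(Z^{\le1}\vv,\tg\vv,Z^{\le1}Q,\tg Q).
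\end{align*}
Lemma \ref{L4}, the list \eqref{p8} and the bound $|\sigma|+|\tau|\le\delta$ show that $Z^{\le1}F_i$ is small for $i=1,2,3$. Applying $\cT$ to \eqref{p3} and using \eqref{u5}, we get
\begin{equation}\label{u6}
c_v\cT\varphi+\omega\cdot\pz^2\vv-\kappa\,\pz^2\varphi=\pz F_3+\ep\cO(Z^{\le1}\cT\tau,\fm,\fm Z\tau).
\end{equation}

Let $P=1$ or $P=Z_i$, and set
\[
D_0=[(\pz^2\vv,\zeta,\pz\varphi)]^2,\qquad D_1=[Z(\pz^2\vv,\zeta,\pz\varphi)]^2 .
\]
We apply $\widehat P$ to \eqref{u3}, \eqref{u4} and \eqref{u6}. Then $(\zeta_P,\vv_P,\varphi_P)$ solves a system with the same left-hand sides. For $P=Z_i$ there are three kinds of additional terms.
\begin{itemize}
\item The terms $\fm\cO(\zeta_P,\vv_P,\varphi_P)$ from \eqref{u1} are small.
\item The commutator with $\vv\cdot\tg$ in \eqref{u3} is bounded by $|Z^{\le1}\vv||\tg\zeta|$, which is small by \eqref{p8}.
\item The linear commutators are $\cO(\pz^2\vv,\zeta,\varphi)$ in the first two equations and $\pz\cO(\pz\vv,\pz\varphi)$ in the third. The functions in brackets have $[\,\cdot\,]^2\lesssim D_0$.
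\end{itemize}

We multiply the three equations by $\zeta_P$, $-\pz^2\vv_P$ and $\varphi_P$ in $\langle\cdot,\cdot\rangle$. The coupling terms $(\zeta_P+\varphi_P)\,\omega\cdot\pz^2\vv_P$ cancel. In the third equation we integrate by parts in $z$. The term $\ep Z^2\cT\tau$ is integrated by parts once in $\omega$, and it then contributes at most $C[\ep Z^{\le2}\varphi][Z^{\le1}\cT\tau]$. This is negligible by Lemma \ref{L4}.

The acceleration of the ball needs care, since $h''$ fails to be square integrable in time when $\gamma\ge3/2$. The function $\widehat Pf=\cO(f)$ does not depend on $z$, and $\pz\vv_P$ has zero mean in $z$. Hence, for each $\omega$,
\[
\Big|\int_0^1(1-z)\,\pz^2\vv_P\dd z\Big|=\big|\pz\vv_P|_{z=0}\big|\lesssim\|\pz\vv_P\|_{L^2_z}^{1/2}\|\pz^2\vv_P\|_{L^2_z}^{1/2}.
\]
By the inequalities of Young and H\"older, and since $\nu\gtrsim1$, the contribution of $f$ is at most
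\[
\frac\mu4[\pz^2\vv_P]^2+C\|\nu^{3/4}f\|^{4/3}\|\pz\vv_P\|^{2/3}\le\frac\mu4[\pz^2\vv_P]^2+C\ff^{4/3}.
\]
Altogether,
\begin{equation}\label{u7}
\frac{\rm d}{{\rm d}t}\Big(\|\zeta_P\|^2+\|\pz\vv_P\|^2+c_v\|\varphi_P\|^2\Big)+\mu[\pz^2\vv_P]^2+\kappa[\pz\varphi_P]^2\lesssim kD_0+\theta_0[\zeta_P]^2+\theta_0^{-1}kD_0+\mathcal R
\end{equation}
for any $\theta_0\in(0,1)$.

To obtain dissipation for $\zeta_P$, let $I_P=\int_{\mathcal M}\zeta_P\,\omega\cdot\vv_P\,A^{-2}g^{-1}$. We multiply the second equation by $\zeta_P\omega$ and the first by $\omega\cdot\vv_P$. After an integration by parts the transport term is bounded by
\[
\big\langle|\vv||\tg\vv_P|+(|\vv|+|\tg\vv|)|\vv_P|,|\zeta_P|\big\rangle,
\]
which is negligible. The term with $f$ is at most $C\ff$. Using Poincar\'e's inequality we find
\begin{equation}\label{u8}
\frac{\rm d}{{\rm d}t}I_P+\frac12[\zeta_P]^2\lesssim[\pz^2\vv_P]^2+[\pz\varphi_P]^2+kD_0+\mathcal R .
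\end{equation}
We add a small multiple of \eqref{u8} to \eqref{u7}, and then fix $\theta_0$ small. This gives functionals $\cE_k\approx\|Z^k(\pz\vv,\zeta,\varphi)\|^2$, $k=0,1$, with
\begin{equation}\label{u9}
\cE_0'+c_1D_0\lesssim\mathcal R,\qquad \cE_1'+c_1D_1\lesssim D_0+\mathcal R .
\end{equation}
Here and below $c_1$ is a positive constant. For later use we note that
\begin{equation}\label{u10}
[Z^{\le1}\vv]^2+[Z^{\le1}\tg X]^2+[\pz^2\tau]^2\lesssim D_0+D_1+\delta D .
\end{equation}
Indeed, all terms in these expressions that are not controlled by $D_0+D_1$ carry a factor $\ep$ and are small.

\subsection{The second normal derivative of the density}

Here the third derivatives of $\vv$ have to cancel exactly. We therefore use the true normal component $U=\vn\cdot\vv$. Equation \eqref{C} and the scalar product of \eqref{M} with $\vn$ read
\begin{align*}
\cD\sigma+\pz U&=\ep\cO(Z^{\le1}\vv,\fm),\\
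\cD U+e^\tau|\vn|^2\zeta-\mu_1\pz^2U&=\cOs(\pz\tau,\tg\tau\otimes\tg\vv)+\vn\cdot\cF+\cO(f)\\
&\qquad+\ep\cOs(Z\sigma,Z\tau,Z^{\le1}\vv,Z^{\le1}\tg\vv,\vv\otimes\vv),
\end{align*}
where $\mu_1=(\frac43\mu+\eta)|\vn|^2e^{\tau/2-\sigma}\approx1$. We apply $\pz^2$ to the first equation and $\mu_1^{-1}\pz$ to the second, and add. The terms $\pz^3U$ cancel, and $\xi=\pz\zeta+\mu_1^{-1}\pz U$ satisfies
\[
\cD\xi+\mu_1^{-1}e^\tau|\vn|^2\,\xi=\cOs(\vv,\tg X,\pz^2\tau,f)+N .
\]
With $\Gamma=|\vv|+|\tg X|$, the remainder $N$ is a sum of small terms and of terms bounded by
\[
\Gamma\big(\Gamma+|\tg^2X'|+|\cD\sigma|+|\cD\tau|\big)\qquad\text{or}\qquad\Gamma\,|\tg X'|^2 .
\]
The small terms are $\pz(\vn\cdot\cF)$, the terms with a factor $\ep$, and the commutator $(|\vv|+|\tg\vv|)|\tg^2\sigma|$. The two displayed products have the types $(H,d),(Z,d)$ and $(0,e),(*,d),(*,d)$. The function $\xi$ has both types $(0,e)$ and $(0,d)$. So $\langle N,\xi\rangle$ is negligible by Rule 2. By \eqref{u2} and \eqref{u10}, the functional $\cE_2=\|\xi\|^2$ satisfies
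\begin{equation}\label{u11}
\cE_2'+c_1[\pz\zeta]^2\lesssim D_0+D_1+\mathcal R .
\end{equation}

\subsection{Second tangential derivatives}

Let $P=gY_iY_l$. The functions $\sigma_P$ and $\tau_P$ have type $(0,e)$, but we have no bound for them of type $(0,d)$. Linear commutators must therefore be kept in divergence form. Put
\[
B=\omega\cdot\vv_P-\widehat P(\omega\cdot\vv)=\cO(Z^{\le1}\vv).
\]
This function vanishes on $\partial\mathcal M$. Applying $\widehat P$ to \eqref{C}--\eqref{T} gives
\begin{align}
\cD\sigma_P+\td\vv_P&=\frac{h'}{g\nu}\sigma_P+\pz B+N_\sigma,\label{u12}\\
\cD\vv_P+e^\tau\tg(\sigma_P+\tau_P)-e^{-\sigma}\widehat P\,\td\bT&=\cOs(Z^{\le1}\tg X,f)+N_v,\label{u13}\\
c_v\cD\tau_P+\td\vv_P-\kappa e^{-\sigma-\tau}\widehat P\,\td\vH&=c_v\frac{h'}{g\nu}\tau_P+\pz B+N_\tau .\label{u14}
\end{align}
With
\[
N_0=|Z^{\le2}\vv||\tg X|+|Z^{\le1}\vv||Z^{\le1}\tg X|+\ep\big(|Z^{\le2}\vv|+|Z^{\le1}\tg\vv|+\fm\big),
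\]
the remainders satisfy $|N_\sigma|\lesssim N_0$ and
\begin{align*}
|N_v|&\lesssim N_0+S_1|Z^{\le1}(\tg X,\td\bT)|+S_2|(\tg X,\td\bT)|+\fm|\vv_P|+|Z^{\le2}\cF|,\\
|N_\tau|&\lesssim N_0+S_1|Z^{\le1}\td\vH|+S_2|\td\vH|+|Z^{\le2}\cG| .
\end{align*}
We multiply \eqref{u12}, \eqref{u13}, \eqref{u14} by $\sigma_P$, $e^{-\tau}\vv_P$, $\tau_P$, and sum over $i,l$.

\medskip\noindent
{\it Time derivatives.} By \eqref{u2}, the first and third equations leave on the right-hand side
\[
\Big(\frac12-a\Big)\Big\langle\frac{h'}{g\nu},\,\sigma_P^2+c_v\tau_P^2\Big\rangle .
\]
This is non-positive in Case I, and it is $\lesssim VE$ in Case II. In the second equation the weight $e^{-\tau}$ produces $\langle\cD\tau\,\vv_P,e^{-\tau}\vv_P\rangle$. This term has the types $(Z,d),(H,d),(0,e)$ and is negligible.

\medskip\noindent
{\it First order terms.} Their sum is $\langle\ep\cO(\vv_P),\sigma_P+\tau_P\rangle$, which is negligible.

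\medskip\noindent
{\it The terms with $B$.} We have $\langle\pz B,\tau_P\rangle=-\langle B,\pz\tau_P\rangle$. In the term with $\sigma_P$ we move one tangential derivative to $B$ and then $\pz$ to $\sigma$. Thus
\[
|\langle\pz B,\sigma_P+\tau_P\rangle|\lesssim[Z^{\le2}\vv][Z\zeta]+[Z^{\le1}\vv][\tg\tau_P].
\]
Each product contains a factor controlled by \eqref{u10}. The other factor is absorbed by the diffusion terms, after Poincar\'e's inequality.

\medskip\noindent
{\it Diffusion terms.} By \eqref{p1},
\[
\td\vH=\pz(\vn\cdot\vH)+\sum_iZ_i(\ep\,\mathbf a_i\cdot\vH)+\ep\cO(\vH).
\]
The function $\widehat P(\vn\cdot\vH)$ vanishes on $\partial\mathcal M$. Hence, for $\phi=e^{-\sigma-\tau}\tau_P$,
\[
-\langle\widehat P\,\td\vH,\phi\rangle=\big\langle P\vH+\cO(Z^{\le1}\vH),\tg\phi\big\rangle+\big\langle\ep\cO(Z^{\le2}\vH),\phi\big\rangle .
\]
By \eqref{p8}, up to small terms,
\[
P\vH+\cO(Z^{\le1}\vH)=e^{3\tau/2}\tg\tau_P+\cOs(Z^{\le1}\tg\tau).
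\]
Also $\tg\phi=e^{-\sigma-\tau}\tg\tau_P+\cOs(\tau_P\tg X)$, and $\tau_P\tg X$ is small, with the types $(H,w),(Z,e)$. The last scalar product has the types $(*,e),(0,d),(0,w)$. So the expression is at least
\[
c_1[\tg\tau_P]^2-C(D_0+D_1+\mathcal R).
\]

The same computation applies to $\bT$, where the boundary terms vanish because $\vv_P=0$. Its main term is bounded below by $c_1\langle\bS_0(\tg\vv_P),\tg\vv_P\rangle$, since the integrand is non-negative. Integration by parts gives Korn's inequality in the form
\[
\langle\bS_0(\tg\vv_P),\tg\vv_P\rangle\ge\mu[\tg\vv_P]^2-C[\ep\vv_P][\tg\vv_P].
\]

\medskip\noindent
{\it Remainders.} The three terms of $N_0$ have the types
\[
(H,d),(Z,e);\qquad(*,d),(0,e);\qquad(*,d),(0,e).
\]
By Rule 2 they are negligible against any function of type $(0,e)$.

The terms of $N_v$ and $N_\tau$ with the factor $S_1$ have the types $(Z,e),(0,d)$. Those with the factor $S_2$ have the types $(0,e),(Z,d)$. They are paired with $\vv_P$ or $\tau_P$, which have type $(H,w)$, so they are negligible. The last two terms of $N_v$ are small, and $\vv_P$ has type $(0,d)$. The term with $f$ is at most $C\ff$.

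It remains to estimate $\langle|Z^{\le2}\cG|,|\tau_P|\rangle$. The part of $\cG$ with the factor $\ep$ gives $\ep$ times functions of type $(0,e)$ or $(0,d)$, so it is negligible. The viscous heating gives
\[
|G||Z^{\le2}G|+|Z^{\le1}G|^2+S_1|G||Z^{\le1}G|+S_2|G|^2 .
\]
Write $G=G'+\fm\cO$, where $G'$ has the types of $\tg\vv$. With $G'$ in both places, these four products have the types
\[
(*,d),(0,d);\qquad(H,d),(Z,d);\qquad(Z,e),(*,d),(H,d);\qquad(0,e),(*,d),(*,d),
\]
and we use the type $(0,e)$ of $\tau_P$. If one factor $G'$ is replaced by $\fm$, which has level $e$ in every norm, we use the type $(0,w)$ of $\tau_P$ instead. Finally, by \eqref{p5} and \eqref{p6},
\[
\langle\fm^2(1+S_2),|\tau_P|\rangle\lesssim\big(\|\nu\fm^2\|+\lambda\|S_2\|\big)\|\tau_P\|\lesssim\lambda .
\]

\medskip
We conclude that $\cE_3=\sum_P\big(\|\sigma_P\|^2+\|e^{-\tau/2}\vv_P\|^2+c_v\|\tau_P\|^2\big)$ satisfies
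\begin{equation}\label{u15}
\cE_3'+c_1[\tg(gY^2X')]^2\lesssim D_0+D_1+\mathcal R+\iota VE,
\end{equation}
where $\iota=0$ in Case I and $\iota=1$ in Case II.

\subsection{Energy and pointwise bounds}

\begin{Proposition}\label{P1}
There is $\delta>0$, independent of $R$ and $V$, such that \eqref{boot} implies
\begin{align}
\sup_{[0,T_1)}E+\int_0^{T_1}D\dd t&\lesssim R^{-2\beta}+\int_0^{T_1}(\ff+\ff^{4/3})\dd t,\label{u16}\\
\sup_{[0,T_1)\times\mathcal M}(|\sigma|+|\tau|)&\lesssim R^{-2\beta}.\label{u17}
\end{align}
\end{Proposition}

\begin{proof}
Let $\cE=R^{-2\beta}+\cE_0+\theta\cE_1+\theta^2(\cE_2+\cE_3)$ with a small constant $\theta>0$. Then $\cE\approx E$. Inequalities \eqref{u9}, \eqref{u11} and \eqref{u15} give $\cE'+c_1D\lesssim\mathcal R+\iota V\cE$. We fix $\delta$ so small that the term $\sqrt\delta D$ is absorbed.

At $t=0$ we have $g\approx1$. The functions $\sigma=\log j$ and $\tau=(\gamma-1)\log j$ are then $\lesssim1/R$ together with their derivatives. Likewise $\vv$ and its derivatives are $\lesssim V$. So $E(0)\lesssim R^{-2\beta}$ by \eqref{p6}. Now \eqref{u16} follows from \eqref{p5} and Gronwall's lemma, since $VT_1\lesssim1$.

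Let $F$ be $\sigma$ or $\tau$, and let $\bar F$ be its mean in $z$. We have $\|F-\bar F\|_*^2\lesssim E$, so $|F-\bar F|\lesssim\Lambda\lesssim R^{-2\beta}$. Take $p>2$ and the discs from the proof of Lemma \ref{L3}. Sobolev's inequality on each disc gives
\[
\|Y\bar F\|_{L^p(S^2)}\lesssim\sup\big(g^{-\beta/2}A\big)\,\|Z\bar F\|_Z\lesssim R^{-2\beta}.
\]
By Morrey's inequality, the oscillation of $F(t,\cdot)$ on $\mathcal M$ is therefore $\lesssim R^{-2\beta}$.

On $\mathcal M_+=\{\omega_3>0\}$ we have $g\approx\nu\approx1$. Lemma \ref{L4} gives $\|\partial_tF\|_{L^2(\mathcal M_+)}\lesssim R^{-2\beta}\sqrt{VD}$. Integrating over a time interval of length $\lesssim1/V$, we get $\|F(t)\|_{L^2(\mathcal M_+)}\lesssim R^{-2\beta}$. Together with the bound on the oscillation, this proves \eqref{u17}.
\end{proof}

\section{The motion of the ball}\label{s}

\subsection{The force}

Let $4\pi R^2\,\Pi(t)$ denote the right-hand side of \eqref{i6}. By \eqref{h2}, a free ball satisfies
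\begin{equation}\label{s1}
h''=\frac{V^2}{2K}\,\Pi .
\end{equation}
In the variables \eqref{p2},
\[
\Pi=\frac1{4\pi}\int_{S^2}j^{-\gamma}\Big(-\omega_3\,e^{\sigma+\tau}+e^{\tau/2}\,\ve_3\cdot\bS_0(G)\,\omega\Big)\Big|_{z=0}\dd\omega .
\]
With $j_0=1+(1-h)\omega_3$ we have $|j-j_0|\lesssim j/R$ and
\[
W'(h)=\frac1{4\pi}\int_{S^2}\omega_3\,j_0^{-\gamma}\dd\omega .
\]

Assume \eqref{boot}. Since $\tg\vv$ has type $(*,d)$ and $\fm/\nu=Vj^\gamma$, Lemma \ref{L3} yields $|\tg\vv|\lesssim j^{\gamma/2}\sqrt{VD}$. In both Cases I and II, $\int j^{-\gamma/2}\dd\omega\lesssim1$. Using \eqref{p0} and \eqref{u17}, we obtain
\begin{equation}\label{s2}
|\Pi+W'(h)|\lesssim R^{-2\beta}h^{1-\gamma}+\sqrt{VD},\qquad |W'(h)|\lesssim h^{1-\gamma}.
\end{equation}
In both cases $V\int_0^{T_1}h^{1-\gamma}\dd t\lesssim1$ and $\int_0^{T_1}\sqrt{VD}\dd t\lesssim1$. As $V\le R^{-2\beta}$, it follows that
\begin{equation}\label{s3}
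V\int_0^{T_1}|\Pi+W'(h)|\dd t\lesssim R^{-2\beta}.
\end{equation}

For a driven ball $\ff=0$. For a free ball, \eqref{p7}, \eqref{s1} and \eqref{s2} give
\[
\ff\lesssim R^{-2\beta}\,V\big(h^{1-\gamma}+\sqrt{VD}\big).
\]
The function $h^{4(1-\gamma)/3}$ is integrable at $h=0$ if $\gamma<7/4$. This is the only place where that restriction is used. Hence $\int_0^{T_1}(\ff+\ff^{4/3})\dd t\lesssim R^{-2\beta}$ for a driven ball, for a free ball in Case II, and for a free ball in Case I with $\gamma<7/4$. In each of these situations Proposition \ref{P1} gives
\begin{equation}\label{s4}
\sup_{[0,T_1)}E+\int_0^{T_1}D\dd t+\sup_{[0,T_1)\times\mathcal M}(|\sigma|+|\tau|)\lesssim R^{-2\beta}.
\end{equation}

\subsection{Proof of Theorem \ref{T1}}

In each part, let $[0,T_1)$ be the maximal interval on which the strong solution exists, satisfies \eqref{boot}, and satisfies the conditions of the relevant case. For large $R$ we have $T_1>0$, and \eqref{s4} is a strict improvement of \eqref{boot}.

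If $h$ is bounded below on $[0,T_1)$, then \eqref{s4} and the table in Section \ref{p:norms} give the bounds required in Lemma \ref{L2}. The solution then extends beyond $T_1$. So it remains only to check the conditions on $h$ and $h'$. Formula \eqref{m1} follows from \eqref{p2}, \eqref{s4} and Lemma \ref{L1}.

\medskip\noindent
{\it Part (i).} We use Case I with $v_*=\sqrt{1-W_\gamma/K}$. Multiplying \eqref{s1} by $h'$ and using \eqref{s3}, we get
\begin{equation}\label{s5}
K\,\frac{h'(t)^2}{V^2}+W(h(t))=K+o(1)\qquad\text{on }[0,T_1).
\end{equation}
Since $0\le W(h)\le W_\gamma$ for $h\le1$, this gives $v_*-o(1)\le|h'|/V\le1+o(1)$. The conditions of Case I are thus strictly improved. By maximality, $h(T_1-)=0$, and $T_1\le2/(v_*V)$. The speed at impact follows from \eqref{s5}.

\medskip\noindent
{\it Part (ii).} Let $H(s)$ solve
\[
2KH''=-W'(H),\qquad H(0)=1,\quad H'(0)=-1 .
\]
Then $KH'^2+W(H)=K$. Hence $H$ decreases to $h_K$ and returns to $1$ in finite time, with $H'=1$. Choose $s_*$ slightly larger than the return time, so that $H\le5/4$ on $[0,s_*]$.

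We use Case II with this $s_*$ and with $h_*=h_K/2$. By \eqref{s1} and \eqref{s3}, the function $s\mapsto h(s/V)$ solves the equation for $H$ with an error that is $o(1)$ in $L^1$. By Gronwall's lemma it is $o(1)$-close to $H$ in $C^1$. The conditions on $h$ and $h'$ are strictly improved, so $T_1=s_*/V$, and the assertions follow.

\medskip\noindent
{\it Part (iii).} If $h_1=0$ we use Case I with $v_*=1$. If $h_1>0$ we use Case II with $h_*=h_1$ and $s_*=1-h_1$. The conditions on $h$ hold by definition, so $T_1=(1-h_1)/V$. By \eqref{s3} the work is
\[
4\pi R^2\,V\int_0^{T_1}\Pi\dd t=4\pi R^2\big(W(h_1)+o(1)\big).
\]
This completes the proof of Theorem \ref{T1}. \qed

\section{Discussion}\label{d}

For $7/4\le\gamma<2$ we have proved contact with finite work for a driven ball, but not collision of a free ball. In this range the acceleration $h''$, which is of order $(T-t)^{1-\gamma}$, does not belong to $L^{4/3}(0,T)$, and the estimate of Section \ref{u:1} fails. We expect part (i) to remain true, but a proof seems to need weaker norms away from the contact point. The borderline case $K=W_\gamma$ is not treated either.

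The initial state of the gas enters the proof only through the compatibility conditions and the bound $E(0)+\sup(|\sigma|+|\tau|)|_{t=0}\lesssim R^{-2\beta}$. The conclusions therefore persist under small symmetric $H^2$ perturbations of this state that respect \eqref{i5}. Part (ii) concerns the first approach to the wall. We make no claim about later times, or about the continuation of the solution after an impact.

The factor $\sqrt\vt$ in \eqref{i4} is essential for our argument. It makes the acoustic Reynolds number of the gap proportional to $\vr d$, and by \eqref{m1} this product stays nearly constant. For hard spheres the mean free path is proportional to $1/\vr$. The Knudsen number of the gap therefore also stays nearly constant up to the impact, so the collision does not rely on the gas becoming rarefied in the gap.

\end{document}
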